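\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}}
\newcommand{\CONGEST}{\ensuremath{\mathsf{CONGEST}}}
\newcommand{\Descend}{\mathrm{Descend}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}[1]{\mathbf{1}[#1]}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}

\title{\bf Faster Deterministic Distributed Coloring\\ Through Staggered Rounding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give faster deterministic distributed algorithms for $(\Delta+1)$-coloring and for the more general $(\deg(v)+1)$-list coloring problem. On $n$-node graphs of maximum degree $\Delta$, our main algorithm takes $\log^{1+o(1)}\Delta\cdot\log n$ rounds in the \LOCAL\ model. The best previous bound of the form $f(\Delta)\cdot\log n$ was $O(\log^2\Delta\cdot\log n)$. As a function of $n$ alone, we obtain $\log^{3/2+o(1)}n$ rounds, improving on $\tilde O(\log^{5/3}n)$. With messages of $O(\log n)$ bits, we obtain $\log^{3/2+o(1)}\Delta\cdot\log n$ rounds for all $\Delta$, and $\log^{1+o(1)}\Delta\cdot\log n$ rounds for $\Delta\le 2^{\sqrt{\log n}}$.

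The main technical tool is a recursive procedure for sampling a color from a list. Two nodes that run it rarely pick the same color, even if an adversary may correlate their random bits in a small fraction of the steps. Such a procedure can be derandomized with defective colorings that have very few colors.
\end{abstract}

\section{Introduction and Related Work}

In the distributed coloring problem, the nodes of an $n$-node network $G=(V,E)$ of maximum degree $\Delta$ must choose colors so that no two neighbors choose the same one. The standard goal is to use $\Delta+1$ colors. Most algorithms solve the more general \emph{$(\deg(v)+1)$-list coloring} problem, in which each node $v$ must choose from its own list $L_v$ of more than $\deg(v)$ colors. Nodes communicate with their neighbors in synchronous rounds. Messages are unrestricted in the \LOCAL\ model and have $O(\log n)$ bits in the \CONGEST\ model \cite{Lin92,Pel00}.

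\paragraph{Early Work and Recursive List Coloring:}
Randomized $O(\log n)$-round algorithms have been known since the 1980s \cite{Lub86,Lin92}. For a long time, the best deterministic bound in terms of $n$ was $2^{O(\sqrt{\log n})}$ \cite{PS96}. Extending an algorithm of Barenboim and Elkin \cite{BE10} to lists, Kuhn \cite{Kuh20} solved $(\deg(v)+1)$-list coloring in $2^{O(\sqrt{\log\Delta})}\cdot\log n$ rounds by recursively splitting the color space. Rozho\v{n} and Ghaffari \cite{RG20} gave the first polylogarithmic bound.

\paragraph{Rounding and Clustering:}
Ghaffari and Kuhn \cite{GK21} improved the bound of \cite{Kuh20} to $O(\log^2\Delta\cdot\log n)$, which is still the best known polylogarithmic bound in \CONGEST. Their algorithm has $O(\log n)$ phases. Each phase rounds a fractional color assignment in $O(\log\Delta)$ steps and colors a constant fraction of the nodes. Faour et al.\ \cite{FGG23} extended the method to other problems. In the \LOCAL\ model, Ghaffari and Grunau \cite{GG23,GG24} combined rounding with low-diameter clusterings and reached $\tilde O(\log^{5/3}n)$ rounds, the best known bound in terms of $n$.

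\paragraph{Small Degrees and Lower Bounds:}
For small $\Delta$, the fastest $(\Delta+1)$-coloring algorithm is due to Fuchs and Kuhn \cite{FK26} and takes $O(\sqrt\Delta+\log^*n)$ rounds. It was recently shown that deterministic algorithms need $\Omega(\sqrt{\log n/\log\log n})$ rounds in general, even for $O(\Delta)$ colors \cite{LB26}.

\paragraph{Distributed Matching:}
For maximal matching, the $\tilde O(\log^{5/3}n)$ bound has been improved to $\tilde O(\log^{8/5}n)$ by Ghaffari and Grunau \cite{GG26} and to $\tilde O(\log n)$ by Brandt, Latypov, and Schneider \cite{BLS26}. For vertex coloring it has remained the state of the art (see the account in \cite{BLS26}).

\subsection{Contributions and Main Ideas}

\paragraph{Sampling Against Correlated Coins:}
A rounding step in \cite{GK21} lets the nodes decide in the order given by a defective coloring. With $O(1/p)$ colors, only a $p$-fraction of the edges, by weight, have endpoints that decide at the same time. Each step may then lose a factor $1+O(p)$. As there are $\log\Delta$ steps, one takes $p\approx1/\log\Delta$, and a phase costs $\log^2\Delta$ rounds.

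We restate this method as a game between two nodes. Each node runs a $T$-step randomized \emph{sampler} that picks a color from its list. In each step, with probability $p$, an adversary chooses how their random bits are correlated. We call such an execution \emph{$p$-coupled} (Definition~\ref{def:coupled}). Samplers that withstand this adversary can be derandomized in about $T/p$ rounds. We construct samplers for which $T/p$ is almost linear in the number of bits to be chosen.

\begin{theorem}\label{thm:sampler}
Let $R\ge2$, let the color space have size $C\ge4$, and let $\lambda=\log\log C$. There are $T\le R\cdot2^{O(\sqrt{\log R})}\lambda$ and $p\ge2^{-O(\sqrt{\log R})}/\lambda$ such that every nonempty list $L$ of at most $2^R$ colors has a $T$-step sampler with the following properties. It outputs a color from $L$ with probability at least $3/4$, and otherwise outputs $\bot$. In every $p$-coupled execution, the samplers of two lists $L,L'$ output the same color with probability at most $2/\sqrt{|L||L'|}$.
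\end{theorem}

To see the idea, suppose that both lists are $\{0,1\}^R$ and that the nodes choose their bits from left to right. If one node is ahead, its next bit does not affect the chance of a collision, since the other node will have to match it either way. Correlation thus helps the adversary only when both nodes choose the \emph{same position} at the same time. We therefore stagger the nodes by random delays, and we treat pairs with similar delays recursively. Each level of the recursion costs only a constant factor in time.

With general lists, the adversary can also steer the node that is ahead into a part of the color space where its list is comparatively sparse. To prevent this, each node runs many independent copies of every recursive call and selects one at the end. The adversary cannot bias most copies at once.

\paragraph{\boldmath$(\Delta+1)$-List Coloring:}
Derandomizing these samplers gives our main theorem.

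\begin{theorem}\label{thm:main}
Every $(\deg(v)+1)$-list coloring instance with a color space of size $\poly(\Delta)$ can be solved deterministically in $2^{O(\sqrt{\log\log\Delta})}\cdot\log\Delta\cdot\log n$ rounds in the \LOCAL\ model.
\end{theorem}

\paragraph{Graphs of Large Degree:}
For large $\Delta$, we first use a clustering to shorten all lists to $2^{O(\sqrt{\log n})}$ colors, and then apply the samplers.

\begin{theorem}\label{thm:n}
Every $(\deg(v)+1)$-list coloring instance with a color space of size $\poly(n)$ can be solved deterministically in $2^{O(\sqrt{\log\log n})}\cdot\log^{3/2}n$ rounds in the \LOCAL\ model.
\end{theorem}

Together, the two theorems improve the best known bound for $(\Delta+1)$-coloring for all $\Delta\ge\log^{2+\eps}n$, for any constant $\eps>0$.

\paragraph{Small Messages:}
The copies in Theorem~\ref{thm:sampler} require large messages. Two variants without copies improve on \cite{GK21} in the \CONGEST\ model.

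\begin{theorem}\label{thm:congest}
In the \CONGEST\ model, every $(\deg(v)+1)$-list coloring instance with a color space of size $\poly(\Delta)$ can be solved deterministically in
\begin{enumerate}
\item[(i)] $O(\log^{3/2}\Delta\cdot(\log\log\Delta)^2\cdot\log n)$ rounds, and in
\item[(ii)] $2^{O(\sqrt{\log\log\Delta})}\cdot\log\Delta\cdot(\log n+\log^2\Delta)$ rounds.
\end{enumerate}
If $|L_v|\ge2\deg(v)$ for all $v$, the term $\log^2\Delta$ in (ii) can be dropped.
\end{theorem}

The natural target is $\tilde O(\log n)$ rounds for all $\Delta$, as for maximal matching. We do not reach it, and it remains open. So does the bound of Theorem~\ref{thm:main} in \CONGEST\ for all $\Delta$.

\paragraph{Relation to Earlier Techniques:}
Rounding along a weighted defective coloring is due to \cite{GK21,FGG23}. Descending through the color space in proportion to list sizes comes from \cite{Kuh20,BKM20}. Random delays are a classic scheduling tool \cite{LMR94}, and our schedules were inspired by the rarely intersecting random paths of \cite{BPP98}. The plan of Section~\ref{sec:large}, to round first inside clusters defined by head starts \cite{MPX13} and then between clusters, is that of \cite{GG23,GG24}. Our analysis of the head starts resembles localization arguments for directed polymers \cite{CSY03}.

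\section{Model and Preliminaries}

\paragraph{Mathematical Preliminaries:}
Logarithms are to base $2$. The color space is $\{0,\dots,C-1\}$, where $C\geq 4$ is a power of two. A \emph{dyadic interval} of \emph{depth} $j$ is the set of all colors with a given $j$-bit prefix. Two dyadic intervals are nested or disjoint. By Hoeffding's inequality, the average of $K$ independent variables in $[0,B]$ exceeds its mean by $\delta$ with probability at most $\exp(-2\delta^2K/B^2)$.

\paragraph{Communication Model:}
Nodes have unique $O(\log n)$-bit identifiers and know $n$, $\Delta$, and $C$. Local computation is unrestricted, as usual, and our algorithms make use of this. We assume that a proper $q$-coloring is given. The identifiers provide $q=\poly(n)$, and $O(\log^*n)$ rounds of \CONGEST\ provide $q=O(\Delta^2)$ \cite{Lin92}. Since $\Delta$ and $R$ only serve as upper bounds, we may assume that they exceed a large constant.

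\paragraph{List Coloring:}
When a node is colored, its neighbors remove that color from their lists. The uncolored nodes then again form a $(\deg(v)+1)$-list coloring instance. Given node weights $w_v>0$, we write $w(U)=\sum_{v\in U}w_v$, and $w_e=\min\{w_u,w_v\}$ for an edge $e=\{u,v\}$. Every $(\deg(v)+1)$-list coloring instance satisfies
\begin{equation}\label{eq:lists}
\sum_{e=\{u,v\}}\frac{2w_e}{\sqrt{|L_u||L_v|}}\le\sum_{e=\{u,v\}}w_e\Big(\frac1{|L_u|}+\frac1{|L_v|}\Big)\le w(V).
\end{equation}

\paragraph{Defective Colorings:}
We use the following result of Ghaffari and Kuhn.

\begin{theorem}[{\cite[Lemma 2.3 of the arXiv version]{GK21}}]\label{thm:defective}
Let the edges have nonnegative weights and let $p\in(0,1]$. A coloring with $\lceil2/p\rceil$ colors in which monochromatic edges carry at most a $p$-fraction of the total weight can be computed deterministically in $O(1/p+\log^*q)$ rounds, with messages of $O(\log q)$ bits.
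\end{theorem}

\paragraph{Coupled Executions:}
Let $\Omega$ be the set of bit strings of some fixed length. A \emph{$T$-step sampler} reads one uniformly random string from $\Omega$ per step. Its output is a function of these $T$ strings.

\begin{definition}[Coupled Execution]\label{def:coupled}
A random sequence $(\xi_i,\xi_i')_{i\le T}$ in $\Omega\times\Omega$ is \emph{$p$-coupled} if the following holds for all $i$. Conditioned on all earlier pairs, $(\xi_i,\xi'_i)$ has distribution $(1-p)\cdot\mathrm{uniform}+p\cdot\nu$, where $\nu$ has uniform marginals and may depend on the earlier pairs. In a \emph{$p$-coupled execution} of two samplers, one reads the $\xi_i$ and the other reads the $\xi_i'$.
\end{definition}

Conditioned on any history of both samplers, the definition gives two facts.
\begin{enumerate}
\item[(F1)] The future strings of either sampler alone are independent and uniform.
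\item[(F2)] If each sampler reads one bit, at a fixed position, in each of the next $k$ steps, then every outcome of these $2k$ bits has probability between $(1-p)^k4^{-k}$ and $(1+p)^k4^{-k}$.
\end{enumerate}
The next lemma is the rounding method of \cite{GK21,FGG23} in this language.

\begin{lemma}\label{lem:derand}
Let every node $v$ have a function $\cost_v:\Omega^T\to\mathbb R$. Let every edge $e$ have a function $\cost_e:\Omega^T\times\Omega^T\to\mathbb R$ that both endpoints know. In $O(T(1/p+\log^*q))$ rounds, the nodes can deterministically choose $T$ strings each, with total cost at most
\[
\sum_v\E[\cost_v]+\sum_e\max\E[\cost_e],
\]
where the maximum is over $p$-coupled sequences. Apart from the messages of Theorem~\ref{thm:defective}, only the chosen strings are sent.
\end{lemma}
\begin{proof}
First let $T=1$. Let $a_e$ be the average of $\cost_e$, and let $m_e\ge a_e$ be its largest expectation under a distribution with uniform marginals. By linear programming duality, there are functions $\varphi_e,\psi_e$ with $\varphi_e(\xi)+\psi_e(\xi')\ge\cost_e(\xi,\xi')$ and $\E\varphi_e+\E\psi_e=m_e$. Both endpoints compute the same such pair.

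Apply Theorem~\ref{thm:defective} with edge weights $m_e-a_e$, and replace the cost of every monochromatic edge by $\varphi_e+\psi_e$. For independent uniform strings, the modified total cost has expectation at most $\sum_v\E[\cost_v]+\sum_e((1-p)a_e+pm_e)$. None of its terms involves two nodes of the same color. We process the color classes in turn. Each node picks a string that minimizes the conditional expectation of its own terms, so the conditional expectation of the total never increases.

For general $T$, define costs of histories by backward induction. For a node, the cost of a history is the average cost of its one-step extensions. For an edge, it is $(1-p)a+pm$, where $a$ and $m$ are defined as above from the costs of the one-step extensions. The edge cost of the empty history is $\E[\cost_e]$ for the $p$-coupled sequence that always uses a maximizing $\nu$. Now apply the case $T=1$ to each step in order.
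\end{proof}

\paragraph{Partial Colorings:}
Suppose that nodes have picked candidates $x_v\in L_v\cup\{\bot\}$. An edge $\{u,v\}$ is a \emph{conflict} if $x_u=x_v\neq\bot$. The following lemma turns few conflicts into progress.

\begin{lemma}\label{lem:partial}
Let $A\ge1$ be a constant. Let $c_e\ge0$ be numbers, known to the endpoints of $e$, with $\sum_ew_ec_e\le A\cdot w(V)$. Suppose that for every $U\subseteq V$, we can compute candidates for the nodes of $U$ with
\begin{equation}\label{eq:gain}
w(\{v\in U:x_v\ne\bot\})-\sum_{\text{conflicts }e}w_e\ \ge\ \frac{w(U)}{16}-\sum_{e\subseteq U}w_ec_e.
\end{equation}
Then, with $O(\log^*q)$ additional rounds, we can properly color nodes of total weight at least $2^{-12}w(V)/A$.
\end{lemma}
\begin{proof}
Let $\alpha$ be the power of two with $1/(128A)<\alpha\le1/(64A)$. Let a node join $U$ if its string of $\log(1/\alpha)$ bits is all zero. In one $\alpha$-coupled step, two nodes both join with probability at most $2\alpha^2$. Lemma~\ref{lem:derand} with $T=1$ and $p=\alpha$ thus finds a set $U$ for which the right side of \eqref{eq:gain} is at least $(\alpha/16-2\alpha^2A)w(V)\ge\alpha w(V)/32$. Compute candidates for $U$ and discard the candidate of a lighter endpoint of each conflict. The remaining weight is at least the left side of \eqref{eq:gain}.
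\end{proof}

\section{Distributed List Coloring in General Graphs}\label{sec:general}

We construct the samplers of Theorem~\ref{thm:sampler} in Section~\ref{sec:recursive} and derive Theorem~\ref{thm:main} in Section~\ref{sec:solving}.

\subsection{Basic Recursive Sampling}\label{sec:recursive}

\paragraph{Cells and Tokens:}
Fix a list $L$. For $x\in L$ and an integer $j\ge0$, the \emph{level-$j$ cell} of $x$ is the largest dyadic interval $I\ni x$ with $|L\cap I|\le2^{-j}|L|$, or $\{x\}$ if there is no such interval. The level-$0$ cell is the whole color space. Cells of one level are equal or disjoint, and each level refines the previous one. Cells of level $j>\log|L|$ are single colors.

A level-$j$ cell $I$ contains at most $\log C+1$ cells of level $j+1$. Indeed, no two disjoint subintervals of $I$ both contain more than $2^{-j-1}|L|$ elements of $L$, so the dyadic subintervals with this property form a chain. If the chain is empty, $I$ is the only cell. Otherwise, each cell branches off the chain or is a single color at its end.

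A \emph{token} has a level $j$ and sits on a level-$j$ cell $I$. A \emph{move} takes $t$ steps and reads one bit per step, where $t$ is fixed below. It takes the token to each level-$(j+1)$ cell $I^*\subseteq I$ with probability $|L\cap I^*|/|L\cap I|$, rounded down to a multiple of $2^{-t}$. With the remaining probability, which is at most $(\log C+1)2^{-t}$, the token is \emph{lost} for good.

\paragraph{The Potential:}
Consider a token for $L$ on $I$ and a token for $L'$ on $I'$. Put $J=I\cap I'$, $s=|L\cap J|$, and $s'=|L'\cap J|$. For $\theta\in(0,1)$, define
\[
\Phi_\theta=\frac{s^\theta(s')^{1-\theta}}{|L\cap I|\cdot|L'\cap I'|},
\]
and $\Phi_\theta=0$ if a token is lost. Once $\Phi_\theta$ is zero, it stays zero. If it is positive, we put $\rho=s/s'$. Then
\begin{equation}\label{eq:phi}
\Phi_{\theta\pm\eps}=\rho^{\pm\eps}\,\Phi_\theta,\qquad\text{and}\qquad\Phi_\theta=\frac{\rho^\theta}{|L\cap I|}\quad\text{if }I'\subseteq I.
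\end{equation}
At level $0$, we have $\Phi_{1/2}=1/\sqrt{|L||L'|}$. If both tokens sit on single colors, $\Phi_{1/2}$ is $1$ if the colors agree and $0$ otherwise.

\begin{lemma}\label{lem:solo}
Suppose that the second token stays. Suppose that the first is lost or goes to one of several disjoint subintervals $I_i\subseteq I$, reaching $I_i$ with probability at most $|L\cap I_i|/|L\cap I|$. Then $\Phi_\theta$ does not increase in expectation. The same holds with the roles exchanged, and hence also if both tokens move independently.
\end{lemma}
\begin{proof}
Let $s_i=|L\cap I_i\cap I'|$ and $s_i'=|L'\cap I_i\cap I'|$. The new expectation is at most $\sum_is_i^\theta(s_i')^{1-\theta}$ divided by $|L\cap I|\cdot|L'\cap I'|$. By H\"older's inequality, the sum is at most $s^\theta(s')^{1-\theta}$.
\end{proof}

\paragraph{Parameters:}
We set
\begin{gather*}
\kappa=\lceil\sqrt{\log R}\,\rceil,\quad b=2^\kappa,\quad g=64b,\quad \delta=\frac1{64b^2},\quad\eta=8\delta,\quad\eps=\frac1{2\kappa+2},\\
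M=\big\lceil\eps^{-1}\log(18/\delta)\big\rceil,\qquad\ell_k=Mb^k,\qquad t=\big\lceil\log(4\ell_\kappa(\log C+1))\big\rceil.
\end{gather*}
Let $K$ be the smallest power of two with
\begin{equation}\label{eq:K}
\exp(-2\delta^2K/4^M)\le\delta\cdot2^{-M-t\ell_\kappa},
\end{equation}
and define $p$ by
\begin{equation}\label{eq:p}
(1+p)^{Mt+\log g+\log K}=1+\delta.
\end{equation}
Note that $M=O(\log R)$ and $R<\ell_\kappa\le R\cdot2^{O(\kappa)}$. Further, $\log R\le t=O(\log R+\lambda)$ and $\log K=O(t)$. Hence $1/p=O(Mt/\delta)\le2^{O(\kappa)}\lambda$.

\paragraph{Recursive Sampling Algorithm:}
For $0\le k\le\kappa$, the procedure $\Descend_k$ advances a token by $\ell_k$ levels in exactly $T_k$ steps. The procedure $\Descend_0$ makes $M$ moves, so $T_0=Mt$. The procedure $\Descend_{k+1}$ works as follows.
\begin{enumerate}
\item[(1)] Create $K$ copies of the token. In $\log g$ steps, each copy draws a uniform \emph{delay} $d\in\{0,\dots,g-1\}$.
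\item[(2)] Let $b+g$ \emph{slots} of $T_k$ steps pass. A copy with delay $d$ is \emph{active} in slots $d+1,\dots,d+b$ and runs $\Descend_k$ once in each of them. In the other slots it waits.
\item[(3)] In $\log K$ steps, select one copy uniformly. It replaces the token.
\end{enumerate}
Every token in the recursion reads its own bit position of the strings, one bit per step. By (F1), the copies of one token are therefore independent, also in a coupled execution. By induction, the result of $\Descend_k$ has the same distribution as that of $\ell_k$ consecutive moves. In particular, Lemma~\ref{lem:solo} applies to it.

Consider two tokens of levels $j,j'$ with positive potential. We call them \emph{$k$-separated} if $J$ lies inside one level-$(j+\ell_k)$ cell of $L$ or inside one level-$(j'+\ell_k)$ cell of $L'$. Informally, one token is so far ahead that the other cannot overtake it during $\Descend_k$. Let $\Theta_k=[(k+1)\eps,\,1-(k+1)\eps]$, so that $\Theta_\kappa=\{1/2\}$.

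\begin{lemma}\label{lem:recursion}
Let $0\le k\le\kappa$ and $\theta\in\Theta_k$. Suppose that a token for $L$ and a token for $L'$ run $\Descend_k$ during the same steps of a $p$-coupled execution. Conditioned on any history before these steps, $\Phi_\theta$ grows in expectation by a factor of at most
\begin{enumerate}
\item[(a)] $1+1/b$ in general, and
\item[(b)] $1+\eta$ if the tokens are $k$-separated.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $k$. For $k=0$, Lemma~\ref{lem:solo}, (F2), and \eqref{eq:p} bound the factor by $1+\delta$, which gives both claims.

Now assume the lemma for $k$ and let $\theta\in\Theta_{k+1}$. We may assume that the initial potential is positive. By (F2) and \eqref{eq:p}, step (3) selects each pair of copies with probability at most $(1+\delta)/K^2$. It thus suffices to bound the average potential of the $K^2$ pairs after step (2), and to multiply by $1+\delta$.

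\medskip\noindent\emph{The ratio $\rho$ rarely drifts.}
Fix one copy of each token and condition on the history up to the end of step (1). Let $\Phi^{(i)}_\theta$ and $\rho_i$ be the values for this pair after $i$ slots, and let $\Phi_\theta^{\rm end}=\Phi_\theta^{(b+g)}$. Let $n_i\le b$ count the slots among the first $i$ in which both copies are active. By (a) for $k$ and Lemma~\ref{lem:solo}, the sequence $(1+1/b)^{-n_i}\Phi_{\theta'}^{(i)}$ is a supermartingale for every $\theta'\in\Theta_k$. So between any two stopping times, $\Phi_{\theta'}$ grows in conditional expectation by a factor of at most $(1+1/b)^b\le3$.

Let $\tau$ be the first $i$ with $\Phi_\theta^{(i)}>0$ and $|\log(\rho_i/\rho_0)|>M$, and let $\tau=\infty$ if there is none. If $\tau<\infty$, then \eqref{eq:phi} gives
\[
\Phi_\theta^{(\tau)}\le2^{-\eps M}\big(\rho_0^{-\eps}\Phi^{(\tau)}_{\theta+\eps}+\rho_0^{\eps}\Phi^{(\tau)}_{\theta-\eps}\big).
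\]
Both terms in the parentheses start at $\Phi^{(0)}_\theta$, and $\theta\pm\eps\in\Theta_k$. We apply the factor $3$ once up to $\tau$ and once after $\tau$, and obtain
\begin{equation}\label{eq:drift}
\E\big[\Phi_\theta^{\rm end}\cdot\ind{\tau<\infty}\big]\le18\cdot2^{-\eps M}\Phi_\theta^{(0)}\le\delta\,\Phi_\theta^{(0)}.
\end{equation}

\noindent\emph{Proof of (a).}
Let $d,d'$ be the delays of the two copies. Consider a slot in which both are active, and let $j,j'$ be their levels at its start. The number
\[
y=j'-j-\log(\rho_0|L'|/|L|)
\]
is the same for all such slots. It equals $y_0+(d-d')\ell_k$, where $y_0$ does not depend on the delays. Call the delays \emph{bad} if $|y_0+(d-d')\ell_k|<2\ell_k$. At most four values of $d-d'$ are bad. By (F2), the delays are bad with probability at most $4(1+\delta)/g$. In that case we use $\E[\Phi_\theta^{\rm end}]\le3\Phi^{(0)}_\theta$.

Suppose now that $y\ge2\ell_k$. The case $y\le-2\ell_k$ is symmetric. Consider a slot in which both copies are active and that starts before time $\tau$ with positive potential. We claim that the copies are $k$-separated at its start. This is clear if $I'$ is a single color. Otherwise $s'\le2^{-j'}|L'|$, and since $M\le\ell_k$,
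\[
s=\rho s'\le2^M\rho_0\,2^{-j'}|L'|=2^{M-y-j}|L|\le2^{-j-\ell_k}|L|.
\]
So $J$ lies inside a level-$(j+\ell_k)$ cell of $L$, as claimed. By (b) for $k$, the sequence $(1+\eta)^{-n_i}\Phi_\theta^{(i)}$ stopped at $\tau$ is a supermartingale. Hence $\E[\Phi_\theta^{\rm end}\cdot\ind{\tau=\infty}]\le(1+\eta)^b\Phi_\theta^{(0)}$.

Adding \eqref{eq:drift} and the contribution of bad delays, and including step (3), the total factor is at most
\[
(1+\delta)\Big((1+\eta)^b+\delta+\frac{12(1+\delta)}g\Big)\le(1+\delta)\Big(1+\frac1{4b}+\delta+\frac1{4b}\Big)\le1+\frac1b.
\]

\noindent\emph{Proof of (b).}
Let $I,I'$ be the initial cells, and let $j$ be the initial level of the first token. By symmetry, we may assume that $J$ lies in a level-$(j+\ell_{k+1})$ cell $I^*\subseteq I$ of $L$. If $J=I$, then $I^*=I$. The first token then stays on $I$ with certainty, and Lemma~\ref{lem:solo} gives the claim. So assume that $J=I'\subseteq I^*$.

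Let $Y$ be the final cell of one copy of the first token. Let $X_1,\dots,X_K$ be the final cells of the copies of the second token. Define
\[
\pi=\frac{|L\cap I^*|}{|L\cap I|}\qquad\text{and}\qquad f_i=\Big(\frac{|L\cap X_i|}{\rho_0\,|L'\cap X_i|}\Big)^\theta,
\]
with $f_i=0$ if copy $i$ is lost. By \eqref{eq:phi}, the final potential of the pair $(Y,X_i)$ is
\[
\Phi_\theta^{(0)}\cdot\ind{Y=I^*}\cdot f_i/\pi.
\]
If $f_i>2^M$ and this potential is positive, then $\tau<\infty$ for this pair. By \eqref{eq:drift}, such outcomes contribute at most $\delta\Phi_\theta^{(0)}$ to the expected average over $i$.

It remains to bound $\E[\ind{Y=I^*}\cdot F]$, where $F=\frac1K\sum_if_i\cdot\ind{f_i\le2^M}$. The $f_i$ are independent. A copy ends on a cell $X$ with probability at most $|L'\cap X|/|L'\cap I'|$, so $\E[f_i^{1/\theta}]\le1$, and thus $\E[f_i]\le1$. Hoeffding's inequality and \eqref{eq:K} give
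\[
\Pr[F>1+\delta]\le\delta\cdot2^{-M-t\ell_\kappa}.
\]
Next, $\Pr[Y=I^*]$ is at most $\pi$ and is a multiple of $2^{-t\ell_\kappa}$. If it is zero, there is nothing to bound. Otherwise $\pi\ge2^{-t\ell_\kappa}$. However $Y$ and $F$ are correlated, we then have
\[
\E[\ind{Y=I^*}\cdot F]\le(1+\delta)\pi+2^M\Pr[F>1+\delta]\le(1+2\delta)\pi.
\]
Including step (3), the total factor is at most $(1+\delta)(1+3\delta)\le1+\eta$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:sampler}]
The sampler runs $\Descend_\kappa$ on a token of level $0$. Since $\ell_\kappa>R$, the token is lost or ends on a single color, which the sampler outputs. It is lost with probability at most $\ell_\kappa(\log C+1)2^{-t}\le1/4$. The collision bound is Lemma~\ref{lem:recursion}(a) for $k=\kappa$ and $\theta=1/2$. Finally, $T_{k+1}=(b+g)T_k+\log g+\log K=O(b)\cdot T_k$. Hence $T_\kappa\le2^{O(\kappa)}b^\kappa Mt\le R\cdot2^{O(\kappa)}\lambda$.
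\end{proof}

If all lists are the whole color space, no copies are needed. We use this in Section~\ref{sec:congest}.

\begin{corollary}\label{cor:uniform}
There is a sampler with $T\le R\cdot2^{O(\sqrt{\log R})}$ steps that reads one bit per step and outputs a uniform string in $\{0,1\}^R$, such that the following holds for some $p\ge2^{-O(\sqrt{\log R})}$. In every $p$-coupled execution and for every $r\le R$, two outputs agree on their first $r$ bits with probability at most $2\cdot2^{-r}$.
\end{corollary}
\begin{proof}
Use the construction above with $t=K=1$ for the list $\{0,1\}^R$. A move appends one random bit until the color is complete, and no token is lost. The first $r$ output bits are the output of the same procedure, on the same random bits, for the list and color space $\{0,1\}^r$. If $L$ and $L'$ both equal the color space, then $\rho=1$ throughout. So $F=1$ in the proof of Lemma~\ref{lem:recursion}(b), which is the only place where \eqref{eq:K} was used. The lemma therefore applies and gives the bound.
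\end{proof}

\subsection{Solving Degree + 1 List Coloring}\label{sec:solving}

We state the coloring step with weights, since we need them in Section~\ref{sec:large}.

\begin{lemma}\label{lem:phase}
Suppose that all lists have between $1$ and $2^R$ colors and that
\[
\sum_{e=\{u,v\}}\frac{w_e}{\sqrt{|L_u||L_v|}}\le10\,w(V).
\]
Then nodes of total weight $\Omega(w(V))$ can be properly colored in $R\cdot2^{O(\sqrt{\log R})}\cdot\lambda(\lambda+\log^*q)$ rounds of the \LOCAL\ model, where $\lambda=\log\log C$.
\end{lemma}
\begin{proof}
Neighbors exchange their lists and weights. For a set $U$, apply Lemma~\ref{lem:derand} on $G[U]$ to the samplers of Theorem~\ref{thm:sampler}, with $\cost_v=-w_v\ind{x_v\ne\bot}$ and $\cost_e=w_e\ind{e\text{ is a conflict}}$. This gives \eqref{eq:gain} with $c_e=2/\sqrt{|L_u||L_v|}$. Now apply Lemma~\ref{lem:partial} with $A=20$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
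Compute an $O(\Delta^2)$-coloring and shorten each list to $\deg(v)+1$ colors. By \eqref{eq:lists}, Lemma~\ref{lem:phase} applies to the uncolored nodes with unit weights, $R=O(\log\Delta)$, and $\lambda=O(\log\log\Delta)$. It colors a constant fraction of them in $2^{O(\sqrt{\log\log\Delta})}\log\Delta$ rounds. After $O(\log n)$ repetitions, all nodes are colored.
\end{proof}

\section{Graphs of Large Degree}\label{sec:large}

In this section we prove Theorem~\ref{thm:n}. The algorithm has $N=\lceil60\log n\rceil$ iterations. Each iteration colors some nodes that are adjacent to few clusters, and then improves the clustering for the other nodes.

Let $\mu=\lceil\sqrt{\log n}\,\rceil$ and $r=\lceil N/\mu\rceil+1=O(\sqrt{\log n})$. Every node $x$, colored or not, has a \emph{head start} $h(x)$. It is initially $0$ and grows by at most $1$ per iteration. For a node $v$, define a vector $y_v$, indexed by the nodes $x$ within distance $r$ of $v$ in $G$, and a weight $w_v$ by
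\[
y_{v,x}=2^{h(x)-\mu\cdot\dist(v,x)}\qquad\text{and}\qquad w_v=\frac{\|y_v\|_1}{\|y_v\|_2}\in[1,\sqrt n].
\]
The \emph{center} $c(v)$ is the node $x$ that maximizes $y_{v,x}$, with ties broken by identifiers. Nodes with the same center form a \emph{cluster}. Since $y_{v,v}\ge1$ and $h\le N$, we have $\dist(v,c(v))\le r-1$. We call $v$ \emph{good} if $\|y_v\|_2^2\le10^4\|y_v\|_\infty^2$, and \emph{bad} otherwise.

\begin{lemma}\label{lem:few}
The neighbors of a good node lie in at most $m=10^4\cdot2^{4\mu}$ clusters.
\end{lemma}
\begin{proof}
For a neighbor $u$ of $v$, we have
$y_{v,c(u)}\ge2^{-\mu}y_{u,c(u)}\ge2^{-\mu}y_{u,c(v)}\ge2^{-2\mu}\|y_v\|_\infty$.
If $v$ is good, at most $m$ entries of $y_v$ are this large.
\end{proof}

\begin{lemma}\label{lem:good}
Let $U$ be a set of good uncolored nodes. A subset of weight $\Omega(w(U))$ can be colored in $2^{O(\sqrt{\log\log n})}\sqrt{\log n}$ rounds.
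\end{lemma}
\begin{proof}
We work in $G[U]$. For this step only, shorten the list of each node $v$ to $d_v=\deg_{G[U]}(v)+1$ colors. Let $Q=m\lceil4\log n\rceil$, and call $v$ \emph{large} if $d_v\ge Q$. A large node cuts its sorted list into $k_v=\lfloor d_v/Q\rfloor$ \emph{pieces} of $Q$ consecutive elements and ignores the rest. Note that $k_vQ\ge d_v/2$. Every other node has its whole list as its only piece.

We will select one piece $S_v$ per node such that the set $E'$ of edges with $S_u\cap S_v\ne\emptyset$ satisfies
\begin{equation}\label{eq:pieces}
\sum_{e=\{u,v\}\in E'}\frac{w_e}{\sqrt{|S_u||S_v|}}\le10\,w(U).
\end{equation}
A proper partial coloring of $(U,E')$ from the lists $S_v$ is also proper in $G$. The claim then follows from Lemma~\ref{lem:phase} with $R=\lceil\log Q\rceil=O(\sqrt{\log n})$, $\lambda=O(\log\log n)$, and $q=\poly(n)$.

If an endpoint of $\{u,v\}$ is not large, then $\min\{|S_u|,|S_v|\}=\min\{d_u,d_v\}$. By \eqref{eq:lists}, such edges contribute at most $w(U)$ to \eqref{eq:pieces} for any selection.

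Orient each edge between large nodes away from a lighter endpoint. The pieces of one node lie in disjoint ranges of colors, so at most $k_u+k_v$ pairs of pieces of $u$ and $v$ intersect. For independent uniform selections, we thus have $\Pr[S_u\cap S_v\ne\emptyset]\le1/k_u+1/k_v$. For a piece $S$ of a large node $v$, let $X(v,S)$ count the out-neighbors $u$ with $S_u\cap S\ne\emptyset$, and let $\bar X(v,S)$ be its expectation. Each cluster selects the pieces of its large members so that two conditions hold:
\begin{enumerate}
\item[(1)] For every large node $v$ and piece $S$ of $v$, the contribution of the cluster to $X(v,S)$ is at most twice its expectation plus $4\log n$.
\item[(2)] The sum of $w_v\bar X(v,S_v)$ over its large members $v$ is at most twice its expectation.
\end{enumerate}
Both conditions depend only on the cluster's own selection. A sum $Z$ of independent indicators has $\E[e^Z]\le e^{2\E Z}$. So a uniform selection violates (1) for a given pair $(v,S)$ with probability at most $n^{-4}$, and there are at most $n^2$ pairs. It violates (2) with probability at most $1/2$. Hence a valid selection exists, and the center finds one in $O(r)$ rounds.

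By (1) and Lemma~\ref{lem:few}, $X(v,S_v)\le2\bar X(v,S_v)+Q$. By (2) and \eqref{eq:lists}, the edges between large nodes therefore contribute
\[
\sum_v\frac{w_vX(v,S_v)}Q\le w(U)+4\sum_{e=\{u,v\}}w_e\Big(\frac2{d_u}+\frac2{d_v}\Big)\le9\,w(U).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:bad}
Let $B$ be a set of bad nodes. In $O(r\log^*n)$ rounds, we can increase each head start by $0$ or $1$ so that $w(B)$ is multiplied by at most $0.98$. The weight of every node at most doubles.
\end{lemma}
\begin{proof}
Each node $x$ picks $\sigma_x\in\{-1,1\}$ and increases $h(x)$ if $\sigma_x=1$. Define $\alpha_{v,x}=y_{v,x}/\|y_v\|_1$ and $\beta_{v,x}=y_{v,x}^2/\|y_v\|_2^2$, and put
\[
Y_v=\tfrac32+\tfrac12\sum_x\alpha_{v,x}\sigma_x\in[1,2]\qquad\text{and}\qquad Z_v=\sum_x\beta_{v,x}\sigma_x\in[-1,1].
\]
The weight $w_v$ is multiplied by $Y_v/\sqrt{(5+3Z_v)/2}$, which is at most $2$. The function $z^{-1/2}$ is $\frac12$-Lipschitz on $[1,4]$, so this factor is also at most
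\begin{equation}\label{eq:head}
\frac{Y_v}{\sqrt{5/2}}+\frac32|Z_v|\ \le\ \frac{Y_v}{\sqrt{5/2}}+0.01+57Z_v^2.
\end{equation}
We have $Z_v^2=\sum_x\beta_{v,x}^2+\sum_{x\ne x'}\beta_{v,x}\beta_{v,x'}\sigma_x\sigma_{x'}$. For a bad node, the first sum is at most $\max_x\beta_{v,x}<10^{-4}$.

Multiply the right side of \eqref{eq:head} by $w_v$ and sum over $v\in B$. The result is a sum of node costs and edge costs in the graph that joins nodes at distance at most $2r$. In one $p$-coupled step, $\E[\sigma_x\sigma_{x'}]\le p$. Lemma~\ref{lem:derand} with $T=1$ and $p=10^{-4}$ thus finds signs for which the sum is at most
\[
\Big(\frac{3/2}{\sqrt{5/2}}+0.01+57\cdot2\cdot10^{-4}\Big)w(B)\le0.98\,w(B).
\]
It takes $O(\log^*n)$ rounds in that graph, and each of them takes $O(r)$ rounds in $G$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:n}]
In each iteration, we first apply Lemma~\ref{lem:good} a constant number of times, until at most a $0.49$-fraction of the weight of the good uncolored nodes remains. We then apply Lemma~\ref{lem:bad} to the bad uncolored nodes. Overall, the weight of the uncolored nodes is multiplied by at most $0.98$. It is initially at most $n^{3/2}$, so after $N$ iterations it is less than $1$. As every node has weight at least $1$, all nodes are then colored. Each iteration takes $2^{O(\sqrt{\log\log n})}\sqrt{\log n}$ rounds.
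\end{proof}

\section{List Coloring with Small Messages}\label{sec:congest}

We now prove Theorem~\ref{thm:congest}. Throughout this section, $R=\log C=O(\log\Delta)$ and $q=O(\Delta^2)$.

\subsection{Lazy Tokens}

For part (i), each node has one token, which starts on the whole color space and descends through the dyadic intervals. Let $t=\lceil\log(16R)\rceil$. There are $4R$ slots, each with $t+1$ one-bit steps. The first bit of a slot decides whether the token waits or advances. If it advances from $I$, the other bits take it to each half $I^*$ of $I$ with probability $|L\cap I^*|/|L\cap I|$, rounded down to a multiple of $2^{-t}$. Otherwise it is lost. A token of depth $R$ is \emph{finished}: it stays where it is, and its color is the node's candidate. By Hoeffding's inequality, a token fails to finish with probability at most $2R\cdot2^{-t}+e^{-R/2}\le1/4$.

Let $\eps=1/\sqrt R$ and $\zeta=\eps/16$, and define $p$ by $(1+p)^{t+1}=1+\zeta$. Write $\Phi=\Phi_{1/2}$. For two tokens of depths $j,j'$, define
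\[
\Psi=\begin{cases}\Phi\cdot(1+e^{-\eps|j-j'|})&\text{if neither token is finished or lost,}\\ \Phi&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:lazy}
In one slot of a $p$-coupled execution, $\Psi$ grows in expectation by a factor of at most $e^{\eps^2/2}$.
\end{lemma}
\begin{proof}
We may assume that $\Phi>0$. If a token is finished, Lemma~\ref{lem:solo} applies. So let $j\le j'<R$, and let $a,a'\in\{0,1\}$ indicate whether the tokens advance. By (F2), the joint distribution of the bits of the slot has density in $[1-\zeta,1+\zeta]$ with respect to the uniform distribution.

First let $j=j'$. For independent bits, Lemma~\ref{lem:solo} applies for each value of $(a,a')$, and $a\ne a'$ has probability $1/2$. So $\Psi$ is multiplied in expectation by at most $(3+e^{-\eps})/4\le1-\eps/8$. For coupled bits, the factor is at most $(1+\zeta)(1-\eps/8)\le1$.

Now let $j<j'$, so that $I'\subset I$. Let $I_1$ be the new interval of the first token. Let $\rho_1$ be the ratio $|L\cap I_1'|/|L'\cap I_1'|$ on the new interval $I_1'$ of the second token. By \eqref{eq:phi}, $\Phi$ is multiplied by $FF'$, where
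\[
F=\ind{I_1\supseteq I'}\cdot\frac{|L\cap I|}{|L\cap I_1|}\qquad\text{and}\qquad F'=\sqrt{\rho_1/\rho},
\]
and a factor is zero if its token is lost. We have $\E[F\mid a]\le1$ and $\E[(F')^2\mid a']\le1$. The new value of $\Psi$ is at most
\begin{equation}\label{eq:lazy}
\Phi\cdot FF'+\Phi\,e^{-\eps(j'-j)}\cdot(Fe^{\eps a})(F'e^{-\eps a'}).
\end{equation}
Conditioned on the bits of the first token, the density of the bits of the second has mean $1$ and lies in $[1-\zeta,1+\zeta]$. Its second moment is thus at most $1+\zeta^2$. By the Cauchy--Schwarz inequality, nonnegative functions $H$ and $H'$ of the bits of the first and second token satisfy
\[
\E[HH']\le\sqrt{1+\zeta^2}\cdot\E[H]\cdot\sqrt{\E[(H')^2]}.
\]
Apply this to both terms of \eqref{eq:lazy}. Each of the two terms of $\Psi$ grows by a factor of at most
\[
\sqrt{1+\zeta^2}\cdot\frac{1+e^\eps}2\cdot\sqrt{\frac{1+e^{-2\eps}}2}=\sqrt{1+\zeta^2}\,\cosh(\eps/2)\sqrt{\cosh\eps}\le e^{\eps^2/2}.\qedhere
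\]
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:congest}(i)]
Use unit weights and fix a set $U$ of uncolored nodes. After $i$ slots, consider
\[
\exp\Big(\frac{4R-i}{2R}\Big)\sum_{e\subseteq U}\Psi_e\ -\ \sum_{v\in U}\Pr[\text{the token of $v$ finishes}\mid\text{its current state}].
\]
We choose the bits of each slot by Lemma~\ref{lem:derand}, using the terms of this expression after the slot as costs. By Lemma~\ref{lem:lazy}, the expression never increases. Initially, it is at most $\sum_{e\subseteq U}c_e-3|U|/4$ with $c_e=16/\sqrt{|L_u||L_v|}$. At the end, it is at least the number of conflicts minus the number of candidates. This proves \eqref{eq:gain}. By \eqref{eq:lists}, Lemma~\ref{lem:partial} applies with $A=8$ and colors a constant fraction of the uncolored nodes.

To compute the cost of an edge for one slot, its endpoints only need the intervals $I,I'$ and the number of colors of each list in $I$, $I'$, and their halves. These are $O(\log\Delta)$ bits. Since $1/p=O(t\sqrt R)$, all slots together take $O(Rt/p)=O(R^{3/2}\log^2R)$ rounds. We repeat this $O(\log n)$ times.
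\end{proof}

\subsection{Hashing the Lists}

For part (ii), we hash the lists so that Corollary~\ref{cor:uniform} applies. Let $L$ be a nonempty list and $r=\lfloor\log|L|\rfloor$. A function $H:\{0,1\}^R\to\{0,1\}^R$ \emph{spreads} $L$ if the strings in $H(L)$ have at least $2^r/16$ distinct $r$-bit prefixes. The next lemma is the standard probabilistic construction of a disperser \cite{Sip88}.

\begin{lemma}\label{lem:hash}
There are functions $H_1,\dots,H_{2R}$ such that every list whose size is a power of two is spread by at least $R$ of them.
\end{lemma}
\begin{proof}
Choose the functions at random. A list of size $2^r$ with $r\le4$ is always spread. For $r>4$, a union bound over sets of prefixes shows that one function fails to spread it with probability at most $2^{2^r}16^{-2^r}=2^{-3\cdot2^r}$. There are at most $2^{R2^r}$ such lists. So the probability that $R$ functions fail for one of them is at most $2^{R2^r}\cdot2^{2R}\cdot2^{-3R2^r}\le2^{-2R}$. The sum over $r\le R$ is less than $1$.
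\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:congest}(ii)]
All nodes compute the same functions $H_i$ by exhaustive search. The algorithm runs in phases and uses these functions cyclically, one per phase. An uncolored node is \emph{eligible} in a phase if the function $H$ of that phase spreads its current list. All weights are initially $1$.

In a phase, each eligible node $v$ puts $r_v=\lfloor\log|L_v|\rfloor$ and uses the sampler of Corollary~\ref{cor:uniform}. Its candidate is a color $x\in L_v$ such that $H(x)$ agrees with the output on the first $r_v$ bits. Such a color exists with probability at least $1/16$. A conflict on $e=\{u,v\}$ requires the two outputs to agree on their first $\min\{r_u,r_v\}$ bits. In a $p$-coupled execution, this has probability at most
\[
c_e=2\cdot2^{-\min\{r_u,r_v\}}\le\frac4{|L_u|}+\frac4{|L_v|}.
\]
We apply Lemma~\ref{lem:derand} with $\cost_v=-w_v\ind{x_v\ne\bot}$, and with $w_e$ times the indicator of this agreement as $\cost_e$. This gives \eqref{eq:gain}. The edge cost depends on the lists only through $r_u$ and $r_v$, and each step sends one bit. By \eqref{eq:lists} and Lemma~\ref{lem:partial} with $A=4$, we color at least a fraction $\gamma=2^{-14}$ of the eligible weight in $R\cdot2^{O(\sqrt{\log R})}$ rounds.

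We then multiply the weight of each remaining eligible node by $1+\gamma$. Weights are communicated as exponents. The total weight of the uncolored nodes never exceeds its initial value $n$, so each node is eligible in only $O(\log n)$ phases.

Lists only shrink, so $r_v$ takes at most $R+1$ values, each during an interval of phases. In one such interval, all lists of $v$ contain a common set of $2^{r_v}$ colors. By Lemma~\ref{lem:hash}, $v$ is eligible in at least $R$ of any $2R$ consecutive phases of the interval. If $v$ stays uncolored for $P$ phases, it is therefore eligible in at least $P/2-R(R+1)$ of them. Hence $P=O(\log n+R^2)$.

If initially $|L_v|\ge2\deg(v)$, then $v$ always keeps at least half of its list. In this case $r_v$ takes at most two values, and $P=O(\log n+R)=O(\log n)$.
\end{proof}

\end{document}
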